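\documentclass[12pt]{amsart}

\newtheorem{theorem}{\indent\sc Theorem}[subsection]
\newtheorem*{theorem2}{\indent\sc Main Theorem}
\newtheorem*{corollary2}{\indent\sc Corollary}
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newenvironment{remark}{\par\smallskip\indent\textsc{Remark.}}{\par\smallskip}

\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\git}{/\!\!/}
\newcommand{\red}{/\!\!/\!\!/}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

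\begin{document}

\title[Isolated symplectic singularities of rank at least 17]
{The classification of isolated symplectic singularities of rank at least 17}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, in all dimensions at once, the locally simply-connected isolated symplectic singularities
which admit a faithful symplectic action of a 17-dimensional torus.
Each is the Hamiltonian reduction of a vector space by $\C^\times$ or $\SL_2$.
The main tool is an extension theorem, which turns invariants of the normal holonomy of a fixed locus into functions on the singularity.
We deduce that every other locally simply-connected isolated symplectic singularity has a symmetry algebra of dimension at most 528.
\end{abstract}

\maketitle

\section{Introduction}

When Beauville introduced symplectic singularities,
he proposed to classify the isolated ones with trivial local fundamental group (\cite[\S 4]{Beauville}).
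His examples were the closures of minimal nilpotent orbits outside type $C$.

The supply of examples has grown quickly in the last five years.
Bellamy-Bonnaf\'e-Fu-Juteau-Levy-Sommers constructed a 4-dimensional family $\mathcal{Y}(d)$ (\cite{BBFJLS}).
Namikawa gave toric hyper-K\"ahler examples in every even dimension from 4 onwards (\cite{NamRemark});
these include the cones over the 3-Sasakian manifolds of Boyer-Galicki-Mann (\cite{BGM}).
Bourget-Lamouret-Soys\"uren-Sperling found a further series among Coulomb branches (\cite{BLSS}).
Hanany-Kumaran-Liu-Schedler realised that series as reductions by $\SL_2$, and added two more (\cite{HKLS}).
Our starting point is the 4-dimensional example which Berry found in a partial resolution of $\C^4/G_5$ (\cite{Berry}).
It belongs to none of the earlier families, and has 12 $\Q$-factorial terminalisations.
One would like to know where such discoveries must stop.

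We answer this in terms of the \emph{rank} of a singularity,
that is, the dimension of a maximal torus of symplectic automorphisms (see section \ref{cones}).
For a symplectic $G$-module $M$ with moment map $\mu$, write $M \red G = \mu^{-1}(0) \git G$.

\begin{theorem2}
Let $(X,o)$ be a locally simply-connected isolated symplectic singularity, possibly smooth, of any dimension $2n$.
If its rank is at least 17, then $(X,o)$ is analytically isomorphic to the germ at the origin of one of the following:
\begin{enumerate}
\item the vector space $\C^{2n}$;
\item $T^*\C^{n+1} \red \C^\times$, where the weights on $\C^{n+1}$ are positive and pairwise coprime;
\item $\bigl( A \oplus (\C^2 \otimes \C^m) \bigr) \red \SL_2$,
where $A$ is $0$, $\Sym^3 \C^2$, $\Sym^5 \C^2$ or $\Sym^7 \C^2$.
\end{enumerate}
Conversely, all of these satisfy the hypotheses, provided that $n \geq 17$ in (1) and (2), and $m \geq 34$ in (3).
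\end{theorem2}

The varieties (2) are Namikawa's, and include the minimal orbit closures of type $A$.
The varieties (3) are the minimal orbit closures of $\mathfrak{so}_m$,
and the series $g\mathrm{SO}(m)$, $h\mathrm{SO}(m)$, $i\mathrm{SO}(m)$ of \cite{HKLS}.
No presentation of $X$ as a Higgs or Coulomb branch is assumed.

\begin{corollary2}
Let $(X,o)$ be a locally simply-connected isolated symplectic singularity.
\begin{enumerate}
\item[(a)] Unless $X$ has one of the forms (1)--(3), its symmetry algebra has dimension at most 528.
\item[(b)] If its rank is at least 17, then either the class group is trivial,
or it is $\Z$ and there are exactly 2 $\Q$-factorial terminalisations.
\end{enumerate}
\end{corollary2}

The point of the theorem is that the bound on the rank is independent of the dimension.
The published classifications by rank that we know of require it to grow with $n$.
The maximal rank $n$ is treated by Bielawski (\cite{Bielawski}) and Namikawa (\cite{NamToric}).
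For cones over \emph{smooth} contact Fano manifolds, Fang and Occhetta-Romano-Sol\'a Conde-Wi\'sniewski
reached rank about $n/2$ (\cite{Fang}, \cite{ORSW}).
The recent proofs of the LeBrun-Salamon conjecture (\cite{OpenAI}, \cite{HLW}) settle that smooth case,
but most of the varieties in (2) and (3) lie outside it, and we do not use those proofs.
We do not claim that 17 is optimal.
The minimal orbit closure of $E_8$ shows that it cannot be replaced by 8,
and Beauville's problem remains open in small rank.

We work with the hyper-K\"ahler cone metric on $X \setminus \{o\}$, which exists by a theorem of Odaka (\cite{Odaka}),
building on Namikawa-Odaka and Xu-Zhuang (\cite{NO}, \cite{XZ}).
Our first step is to show that, along the fixed locus of an involution,
every polynomial invariant of the normal holonomy group extends to a function on $X$.
We then study singularities with six circle actions whose fixed loci meet like coordinate subspaces.
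A convexity argument produces one invariant, and isolatedness then forces the holonomy group to be $\C^\times$ or $\SL_2$.
This group turns out to be the gauge group.
Finally we reduce the general case to this one, using a theorem of Sylvester-Gallai type.
The idea of passing to a fixed locus on which the isotropy representation splits
is taken from the work of Kennard-Wiemeler-Wilking on positive curvature (\cite{KWW}).

\section{Geometric Preliminaries}

In this section we fix our conventions for hyper-K\"ahler cones and their torus actions.

\subsection{Cones}
\label{cones}

By a \emph{cone} we mean the Riemannian cone $C = \R_{>0} \times S$ over a compact connected manifold $S$,
equipped with a hyper-K\"ahler structure $(I_1,I_2,I_3)$.
Thus $S$ is 3-Sasakian.
Write $n(C)$ for the quaternionic dimension, and regard $C$ as a complex manifold through $I_1$.
The following facts are standard (\cite[Chapter 13]{BG}).

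The group $\pi_1(C)$ is finite.
The Euler field $e$ satisfies $\nabla e = \mathrm{id}$,
and $e, I_1e, I_2e, I_3e$ generate a locally free action of $\HH^\times$.
The subgroup $\C^\times$ acts holomorphically, $j$ acts antiholomorphically, and the symplectic form has degree 2.
The homogeneous holomorphic functions span a finitely generated normal Poisson algebra $\C[C]$,
with spectrum $\overline{C} = C \cup \{o\}$.
The automorphism group $K$ of the hyper-K\"ahler cone is compact.
The moment map identifies $\mathfrak{k} \otimes \C$ with $\C[C]_2$,
which is also the Lie algebra of the group of graded Poisson automorphisms.
We call this the \emph{symmetry algebra}, and its rank the \emph{rank} of $C$.

By \cite{Odaka}, every isolated symplectic singularity is analytically isomorphic to $(\overline{C},o)$
for a canonically associated cone $C$.
Its symmetry algebra, rank and class group are taken to be those of $C$,
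and it is locally simply-connected when $C$ is simply-connected.

Tori acting on $C$ are complexifications of compact tori acting through $K$.
A \emph{subcone} is a connected component of the fixed locus of a closed subgroup of a torus.
It is totally geodesic, and is itself a cone.
Torus orbits are isotropic, so the rank is at most $n(C)$.
We call $C$ \emph{toric} if equality holds.

\subsection{Twistor lines}

An \emph{instanton} on $C$ is a Hermitian bundle $\cE$ with a unitary connection
whose curvature has type $(1,1)$ for each $I_a$, and vanishes on contraction with $e$, hence also with each $I_ae$.
Examples are $T^{1,0}C$, the normal bundle of a subcone, and their tensor powers.
The group $\HH^\times$ acts on $\cE$ by parallel transport along its orbits, and preserves the connection.
Let $\cE(d)$ be the sheaf, on the orbifold $Z_C = C/\C^\times$, of holomorphic sections of degree $d$ for this action.

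Each orbit of $\HH^\times$ gives a \emph{twistor line} $\PP^1 \to Z_C$, on which $\cE(d)$ is a sum of copies of $\cO(d)$.
Hence $\cE(d)$ has no sections for $d < 0$.
A section of $\cE(0)$ is $\HH^\times$-invariant, so it is holomorphic for both $I_1$ and $-I_1$.
The sections of $\cE(0)$ are therefore exactly the parallel sections.

The differential of $t \in \C^\times$ is $t$ times parallel transport.
So if $N$ is a subcone or an $\HH^\times$-orbit, with ideal sheaf $\cI$ and normal bundle $\nu$, then
\begin{equation}
\label{graded}
(\cI^i/\cI^{i+1})_d = \Sym^i \nu^* (d-i).
\end{equation}
Similarly, a function of degree 1 has parallel differential.
If there is a non-zero such function, then $S$ is a round sphere by Obata's theorem (\cite{Obata}), and $\overline{C} = \C^{2n}$.

The next two lemmas are orbifold versions of known results on quaternionic K\"ahler manifolds.
The first is due to Hitchin and Nagatomo-Nitta (\cite{Hitchin}, \cite{NN}),
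and the second is a form of Frankel's theorem (\cite{Frankel}; compare \cite{Fang}).
Proofs are given in the appendices.

\begin{lemma}
\label{vanishing}
If $\cE$ is an instanton on a cone $N$ with $n(N) \geq 2$, then $H^1(Z_N, \cE(-l)) = 0$ for all $l \geq 2$.
\end{lemma}

\begin{lemma}
\label{frankel}
Two subcones $N_1, N_2 \subseteq C$ with $n(N_1) + n(N_2) > n(C)$ intersect.
\end{lemma}

We also need a continuation principle, which for $d=2$ is Nomizu's theorem on Killing fields (\cite{Nomizu}).

\begin{lemma}
\label{continuation}
Let $C$ be simply-connected, and let $\hat{f}$ be a function of degree $d \geq 0$
on the formal neighbourhood of the immersed orbit $\HH^\times \to C$ through $x$.
Then some $f \in \C[C]_d$ has the same Taylor series at $x$ as $\hat{f}$.
\end{lemma}
\begin{proof}
For $y \in C$, let $J^i_y$ be the space of functions of degree $d$ on the $i$-th infinitesimal neighbourhood of the orbit through $y$.
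By \eqref{graded}, the corresponding sheaf on $\PP^1$ is filtered by sums of copies of $\cO(d), \ldots, \cO(d-i)$.
For $i \leq d+1$ these have no $H^1$.
So the $J^i_y$ form real-analytic vector bundles $J^i$ on $C$,
and truncation $J^{d+1} \to J^d$ is an isomorphism.

An element of $J^{d+1}_y$ restricts to the $d$-th neighbourhoods of the orbits through points infinitesimally close to $y$ to first order.
It thus defines a 1-jet of a section of $J^d$ at $y$.
This gives a real-analytic connection on $J^d$,
for which $\hat{f}$ defines a formal horizontal section at $x$.
Radial parallel transport shows that this formal section converges.
By analyticity it continues along every path as a horizontal section,
so it extends to a horizontal section $s$ on $C$.

Let $f(y)$ be the value of $s_y$ at $y$.
Then $f$ is real-analytic, and has the Taylor series of $\hat{f}$ at $x$.
The equations expressing that $f$ is holomorphic of degree $d$ hold to infinite order at $x$, and hence everywhere.
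\end{proof}

\begin{remark}
For simply-connected $C$, any algebraic torus acting faithfully on the germ $(\overline{C},o)$ and preserving a symplectic form
has dimension at most the rank.
This is clear if $C$ is flat.
Otherwise $C$ has holonomy $\Sp(n)$, by \cite{Gallot} and Berger's list.
A vector field of negative degree would be parallel, so there are none,
and the torus preserves the filtration by degree.
It therefore acts faithfully on the associated graded algebra $\C[C]$.
It preserves the degree 2 part of the form, which is non-zero and parallel, so is a multiple of the form of $C$.
\end{remark}

\subsection{Polytopes}

Let a torus $T$ act on $C$.
A \emph{weight vector} is a function $f$ of degree $d > 0$ with $f(tx) = t^w f(x)$ for some character $w$.
Its \emph{slope} is $w/d$.
For an irreducible closed subset $Y \subseteq C$ stable under $T \times \C^\times$,
let $\Pi(Y)$ be the convex hull of the slopes of the weight vectors which do not vanish identically on $Y$.
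This is a rational polytope, since finitely many weight vectors generate $\C[C]$.
If $Y$ is a subcone then $\Pi(Y) = -\Pi(Y)$, as one sees by replacing $f$ with $\overline{f \circ j}$.

An \emph{eigenpoint} of slope $\alpha$ is a point of $C$ at which all weight vectors of other slopes vanish.
Its stabiliser in $T$ has Lie algebra $\ker \alpha$.
Every vertex $\alpha$ of $\Pi(Y)$ is the slope of an eigenpoint in $Y$.
Indeed, take a rational affine function which vanishes at $\alpha$ and is positive on the rest of $\Pi(Y)$.
A multiple of it defines a one-parameter subgroup of $T \times \C^\times$,
and we take the limit of a general point of $Y$.

For a rational cocharacter $\xi$ of $T$,
let $\lambda_\xi$ be the rational cocharacter of $T \times \C^\times$ which acts on weight vectors with weight $d - \xi(w)$.

\begin{lemma}
\label{interval}
Let $W$ be a $T$-stable subcone with $\xi \leq 1$ on $\Pi(W)$.
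If $\lambda_\xi$ fixes $y \in W$, then its weights on $T_y^*W$ lie in $[0,2]$.
\end{lemma}
\begin{proof}
The differentials of weight vectors span $T_y^*W$, so the weights are non-negative.
The Poisson bivector pairs weight $a$ perfectly with weight $2-a$.
\end{proof}

\subsection{The standard cones}

Let $G$ be $\C^\times$ or $\SL_2$.
Call a symplectic $G$-module $M$ \emph{admissible} if $0$ is not a weight,
and its positive weights, listed with multiplicity, are pairwise coprime.
The admissible modules are those in (2) and (3) of the Main Theorem.
Indeed, for $\SL_2$ every summand must be $\Sym^i \C^2$ with $i$ odd,
at most one can contain the weight 3, and none can contain the weight 9.
The following criterion is essentially in \cite{BGM} and \cite{HKLS}.

\begin{lemma}
\label{admissible}
The module $M$ is admissible if and only if every non-zero closed orbit in $\mu^{-1}(0)$ is free.
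\end{lemma}
\begin{proof}
By the Kempf-Ness theorem, the second condition says that a maximal compact subgroup
acts freely on the non-zero zeros of the hyper-K\"ahler moment map.
Under a maximal torus, $M$ is a sum of quaternionic lines, with weights $\pm a_i$.
If $M$ is admissible, an element $g \neq 1$ of the torus fixes at most one of these lines,
and on that line the moment map vanishes only at the origin.

Conversely, suppose that some $a_i$ is zero, or else that some prime $l$ divides two of the $a_i$.
(In the second case $l$ is odd if $G = \SL_2$.)
The corresponding line, or pair of lines, contains a vector $u \neq 0$ at which the moment map of the torus vanishes.
This vector is fixed by the torus or by its subgroup of order $l$.
By equivariance the remaining components of the moment map vanish at $u$ too.
\end{proof}

We call $C$ \emph{standard} if $\overline{C}$ is isomorphic, as a graded Poisson variety,
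to $\C^{2n}$ or to $M \red G$ with $M$ admissible.

\section{Extending Functions from a Fixed Locus}

In this section $N \subseteq C$ is a subcone with $n(N) \geq 2$.
Fix $x \in N$, and let $V = \nu_x$ be the normal space.
Let $G \subseteq \Sp(V)$ be the Zariski closure of the restricted holonomy group of $\nu$.
It is connected and reductive.

\subsection{Leading terms}

Suppose that $0 \neq f \in \C[C]_d$ vanishes to order exactly $i$ along $N$.
By \eqref{graded} its leading term is a non-zero section of $\Sym^i \nu^*(d-i)$.
Hence $i \leq d$, and if $i = d$ then the leading term is parallel.
Let $P_d \subseteq \C[C]_d$ consist of the functions vanishing to order $d$, and let $P = \bigoplus P_d$.
The bracket induced on $\bigoplus \cI^i/\cI^{i+1}$ in degree $-2$ is the fibrewise one.
So taking leading terms at $x$ gives an injection of Poisson algebras
\begin{equation}
\label{leading}
P \hookrightarrow \C[V]^G.
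\end{equation}

\begin{proposition}
\label{extension}
Suppose that $C$ is simply-connected, and that some $\sigma \in K$ fixes $N$ pointwise and acts by $-1$ on $\nu$.
Then \eqref{leading} is an isomorphism.
\end{proposition}
\begin{proof}
Pull the formal neighbourhood of $N$ back to the universal cover $\widetilde{N}$, which is again a cone.
An invariant of degree $d$ gives a parallel section of $\Sym^d \nu^*$ on $\widetilde{N}$.
We lift it order by order to a formal function of degree $d$ on which $\sigma$ acts by $(-1)^d$.
By \eqref{graded}, the obstructions lie in the groups
$$
H^1 \bigl( Z_{\widetilde{N}}, \Sym^{d+l} \nu^* (-l) \bigr), \qquad l = 2, 4, 6, \ldots,
$$
and these vanish by Lemma \ref{vanishing}.
Restrict the resulting formal function to the formal neighbourhood of the orbit through $x$, and apply Lemma \ref{continuation}.
\end{proof}

We record what this means in degree 2.
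Let $K_N \subseteq K$ be the pointwise stabiliser of $N$, which acts faithfully on $V$.
The space $P_2$ consists of the Hamiltonians whose vector fields vanish on $N$.
It is stable under the real structure $f \mapsto \overline{f \circ j}$, so it equals $\mathfrak{k}_N \otimes \C$.
Hence a compact connected group of unitary symplectic transformations of $V$ acts on $C$, through $K_N$,
as soon as its quadratic Hamiltonians lie in the image of \eqref{leading}.

\subsection{The cubic obstruction}

Now let $N$ be a component of the fixed locus of a torus $T$, so that $\nu = \bigoplus \nu_\beta$ over non-zero characters $\beta$.
We say that $T$ is \emph{split} along $N$ if the weights occurring are exactly $\pm e_1, \ldots, \pm e_k$,
for a basis $e_1, \ldots, e_k$ of the character lattice.

In general, the pairing of $\nu_\beta$ with $\nu_{-\beta}$ is a parallel section $q_\beta$ of $\Sym^2 \nu^*$.
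The obstruction to lifting it to $(\cI^2/\cI^4)_2$ is a $T$-invariant class
$$
o_\beta \in H^1 \bigl( Z_N, \Sym^3 \nu^*(-1) \bigr).
$$
We say that $N$ is \emph{obstructed} in $C$ if some $o_\beta$ is non-zero.
These classes are compatible with restriction to $T$-stable subcones containing $N$,
and their vanishing is unaffected by finite covers.
They vanish if some graded automorphism of $C$ fixes $N$ pointwise and acts by $-1$ on $\nu$,
since it fixes $q_\beta$ and negates $o_\beta$.

\begin{lemma}
\label{dichotomy}
Suppose that $C$ is simply-connected and that $T$ acts faithfully.
\begin{enumerate}
\item[(a)] If $N$ is unobstructed in $C$, then some torus of dimension at least $\dim T$ acts on $C$ and is split along $N$.
\item[(b)] If $N$ is obstructed in $C$, then it is obstructed in the component $N' \supseteq N$
of the fixed locus of some subtorus of $T$ of codimension at most 2.
\end{enumerate}
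\end{lemma}
\begin{proof}
In case (a), all further obstructions to lifting $q_\beta$ vanish by Lemma \ref{vanishing}.
By Lemma \ref{continuation} each $q_\beta$ lies in the image of \eqref{leading}.
The $q_\beta$ generate a split torus with one factor for each pair $\pm\beta$,
and there are at least $\dim T$ such pairs.

In case (b), some $o_\beta$ has a non-zero component in the summand of $\Sym^3 \nu^*$ indexed by three weights $\beta_1, \beta_2, \beta_3$.
By invariance $\beta_1 + \beta_2 + \beta_3 = 0$.
Take the identity component of their common kernel.
\end{proof}

\section{Cones with a Split Torus of Dimension Six}

In this section we prove the case of the classification to which all others will be reduced.

\subsection{Statement and set-up}

\begin{theorem}
\label{split}
Let $C$ be a simply-connected cone.
Suppose that a torus $T$ of dimension $k \geq 6$ is split along a component $N$ of its fixed locus, with $n(N) \geq 2$.
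Then $C$ is standard.
\end{theorem}

Put $n = n(C)$, and keep $V$ and $G$ as in the previous section.
Write $T = T_1 \times \cdots \times T_k$ according to the basis $e_p$, and
$$
V = \bigoplus_{p=1}^k (R_p^+ \oplus R_p^-),
$$
where $T$ acts on $R_p^\pm$ by $\pm e_p$.
These are mutually dual $G$-modules, of dimension $m_p$ say.
The element $(-1, \ldots, -1)$ of $T$ acts by $-1$ on $\nu$,
so Proposition \ref{extension} identifies $P$ with $\C[V]^G$.

In particular we may enlarge $T$, by decomposing each $R_p^+$ orthogonally into irreducible $G$-modules.
We therefore assume that every $R_p^+$ is irreducible.
If one is trivial then $P_1 \neq 0$ and $\overline{C} = \C^{2n}$, so we assume that none is.
Order the factors so that $m_1 \leq \cdots \leq m_k$.
As $k \geq 6$ and $n = n(N) + \sum m_p$, we have
\begin{equation}
\label{light}
2(m_1 + m_2 + m_3) < n.
\end{equation}
Let $T' = T_1 \times T_2 \times T_3$,
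and let $F_p$ be the component of the fixed locus of $T_p$ which contains $N$.
At every point of $F_p$, the non-zero weights of $T_p$ are $\pm 1$, each with multiplicity $m_p$.

A weight vector of degree $d$ vanishes to order at most $d$ along $N$, so its weight satisfies
\begin{equation}
\label{cross}
|w_1| + \cdots + |w_k| \leq d.
\end{equation}
Let $\epsilon \in \{\pm 1\}^k$, regarded as a cocharacter, and put $R^\epsilon = \bigoplus_p R_p^{\epsilon_p}$.
By \eqref{cross}, $\lambda_\epsilon$ has non-negative weights on $\C[C]$.
A weight vector has $\lambda_\epsilon$-weight zero precisely when it lies in $P$ and its leading term is a polynomial on $R^\epsilon$.
Thus the fixed locus of $\lambda_\epsilon$ in $\overline{C}$ is
$$
B^\epsilon = R^\epsilon \git G,
$$
and taking limits under $\lambda_\epsilon$ gives a retraction $\pi \colon \overline{C} \to B^\epsilon$.
We write $[v] \in \overline{C}$ for the image of $v \in R^\epsilon$.
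We call $v$ \emph{null} if $[v] = o$, and \emph{semistable} otherwise.

\subsection{Existence of an invariant}

\begin{lemma}
\label{planes}
Every eigenpoint for $T'$ lies in $F_1 \cup F_2 \cup F_3$.
In particular, one of the three coordinates of its slope is zero.
\end{lemma}
\begin{proof}
An eigenpoint $y$ is fixed by a 2-dimensional subtorus of $T'$,
and so by a four-group $\{1, s_1, s_2, s_3\} \subseteq \{\pm 1\}^3$.
Let $Y_i$ and $Y_i'$ be the components of the fixed locus of $s_i$ containing $y$ and $N$ respectively.
Every character of the four-group is trivial on some $s_i$, so $\sum n(Y_i) \geq n$.
Each coordinate equals $-1$ in at most two of the $s_i$,
so $\sum n(Y_i') \geq 3n - 2(m_1+m_2+m_3) > 2n$ by \eqref{light}.
Hence $n(Y_i) + n(Y_i') > n$ for some $i$, and $Y_i = Y_i'$ by Lemma \ref{frankel}.
Finally $Y_i' \subseteq F_p$ whenever the $p$-th coordinate of $s_i$ is $-1$,
as both are totally geodesic and the inclusion holds for their tangent spaces along $N$.
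\end{proof}

\begin{lemma}
\label{exists}
For some distinct $a, b \in \{1,2,3\}$ and some signs, $R_a^\pm \oplus R_b^\pm$ contains a semistable vector.
\end{lemma}
\begin{proof}
Polytopes and eigenpoints in this proof are taken with respect to $T'$.
We first find a $T'$-stable subcone $W$, on which $T'$ acts with 1-dimensional kernel, with the following property:
each eigenpoint of non-zero slope in $W$ lies in some $F_p$, with $p \leq 3$, such that $T_p$ acts non-trivially on $W$.

If some such subcone with 1-dimensional kernel is contained in none of $F_1, F_2, F_3$, then it has the property by Lemma \ref{planes}.
Otherwise take $W = F_3$.
Suppose that $y \in F_3$ is an eigenpoint of non-zero slope outside $F_1 \cup F_2$.
The identity component of its stabiliser is a 2-dimensional torus containing $T_3$,
and has a weight $\beta$ on $T_yC$ which is non-trivial on $T_3$.
Consider the component through $y$ of the fixed locus of $(\ker \beta)^\circ$.
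The torus $T'$ acts on it with 1-dimensional kernel, and it lies in none of $F_1, F_2, F_3$.
This contradicts our assumption, so $F_3$ has the property.

Now $\Pi(W)$ is a centrally symmetric polygon, and so is the unit ball of a norm $\Delta$ on a plane in $\R^3$.
Let $\pm \alpha_1, \ldots, \pm \alpha_s$ be its vertices.
Let $\xi_i^+$ and $\xi_i^-$ be the linear forms which equal 1 on the two edges at $\alpha_i$,
and put $\eta_i = \frac{1}{2}(\xi_i^+ - \xi_i^-)$.
Then
$$
\Delta = |\eta_1| + \cdots + |\eta_s|,
$$
since the difference of the two sides is both linear and even.

Take an eigenpoint $y \in W$ of slope $\alpha_i$, and an index $p$ given by the property above.
The coordinate $w_p$ is a non-zero form on the plane which vanishes at $\alpha_i$.
So $\eta_i = c \, w_p$ for some $c$, and different $i$ give different $p$.
By Lemma \ref{interval}, both $\lambda_{\xi_i^+}$ and $\lambda_{\xi_i^-}$ have weights in $[0,2]$ on $T_y^*W$.
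Hence $\eta_i$ has weights in $[-1,1]$ there.
As $T_p$ has the weight 1 on $T_y^*W$, we get $|c| \leq 1$.

It follows that $\Delta(w) \leq |w_1| + |w_2| + |w_3|$ on the plane.
A weight vector of slope $\alpha_1$ therefore attains equality in \eqref{cross}, with $w_p = 0$ for $p > 3$ and for one $p \leq 3$.
Its leading term is a non-constant invariant on some $R_a^\pm \oplus R_b^\pm$.
\end{proof}

\subsection{The holonomy group}

The next lemma expresses the smoothness of $C$ at the points $[v]$.

\begin{lemma}
\label{free}
Fix $p$ and signs $\epsilon_q$ for $q \neq p$.
Let $v$ be a semistable vector in $R' = \bigoplus_{q \neq p} R_q^{\epsilon_q}$.
For either sign $\epsilon_p$, the following hold.
\begin{enumerate}
\item[(a)] The torus $T_p$ acts trivially on the part of $T^*_{[v]}C$ of $\lambda_\epsilon$-weight 1.
\item[(b)] Every linear form on $R_p^{\epsilon_p}$ is $f(v, \cdot)$
for some invariant $f$ on $R' \oplus R_p^{\epsilon_p}$ which is linear in the second variable.
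In particular, the stabiliser $G_v$ acts trivially on $R_p^\pm$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\lambda^+$ and $\lambda^-$ for the two choices of $\lambda_\epsilon$.
Their common fixed locus is $B' = R' \git G$.
A non-constant homogeneous invariant on $R'$ does not vanish identically on $F_p$, as its leading term shows.
Taking the limit under $\lambda^+$ of a point of $F_p$ at which it is non-zero, we find that $B'$ meets $F_p$.
Since $B' \setminus \{o\}$ is connected and fixed by $T_p$, it lies in $F_p$.
In particular $[v] \in F_p$.

On $T^*_{[v]}C$, the weights of $\lambda^-$ exceed those of $\lambda^+$ by $2w_p$, and both lie in $[0,2]$ by Lemma \ref{interval}.
So $(\lambda^+, \lambda^-)$ has weights $(0,2)$ where $w_p = 1$, and $(2,0)$ where $w_p = -1$.
This proves (a).

It also shows that the part with $w_p = 1$ has a basis $df_1, \ldots, df_{m_p}$,
where the $f_i$ are invariants on $R' \oplus R_p^+$ which are linear in the second variable.
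Likewise the part with $w_p = -1$ has a basis $dg_1, \ldots, dg_{m_p}$ coming from $R' \oplus R_p^-$.
These two parts are dual under the Poisson bivector, so the matrix $\{f_i, g_j\}([v])$ is invertible.
As \eqref{leading} respects brackets, its entries are the pairings of $f_i(v, \cdot)$ with $g_j(v, \cdot)$.
Both families of linear forms are therefore bases, which proves (b).
\end{proof}

\begin{lemma}
\label{exchange}
Let $\{a,b,c\} = \{1,2,3\}$, and take $v_i \in R_i^{\epsilon_i}$ with $(v_a, v_b)$ semistable and $v_c \neq 0$.
Then some multi-homogeneous invariant of positive degree in $v_c$ is non-zero at $(v_a, v_c)$ or at $(v_b, v_c)$.
\end{lemma}
\begin{proof}
Let $Y$ be the closure in $C$ of the $T' \times \C^\times$-orbit of $[v_a, v_b, v_c]$.
By Lemma \ref{free}(b), the coordinate $w_c$ is not identically zero on $\Pi(Y)$.
So it is non-zero at some vertex $\alpha$.
By Lemma \ref{planes}, $\alpha_a = 0$ or $\alpha_b = 0$.
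Take an invariant of slope $\alpha$ which is non-zero at $(v_a, v_b, v_c)$.
\end{proof}

\begin{proposition}
\label{rankone}
Either $G = \C^\times$ and every $R_p^+$ is a non-trivial character,
or $G = \SL_2$ and every $R_p^+$ is $\C^2$.
\end{proposition}
\begin{proof}
Call a non-zero vector of $R_p^\pm$ \emph{extremal} if its line is stable under a Borel subgroup.
Such vectors are null, since $R_p^\pm$ is irreducible and non-trivial.

By Lemmas \ref{exists} and \ref{exchange}, there are distinct $a, c \leq 3$ and a pair $(v_a, v_c)$, with $v_c$ extremal,
at which an invariant of positive degree in $v_c$ is non-zero.
The closure of the $T' \times \C^\times$-orbit of $[v_a, v_c]$ then contains an eigenpoint of slope $\alpha$ with $\alpha_c \neq 0$.
The pairs whose second entry is extremal or zero form a closed $G$-stable set, which has closed image in $B^\epsilon$.
So this eigenpoint is the image of such a pair, and we replace $(v_a, v_c)$ by it.
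Non-constant invariants of $v_a$ alone have slope different from $\alpha$, and so they vanish.
We now have a semistable pair with $v_a$ null and $v_c$ extremal.

By the Hilbert-Mumford criterion, some cocharacter $\gamma$ of $G$ contracts $v_a$ to $0$.
The parabolic subgroup of $\gamma$ shares a maximal torus $H$ with a Borel subgroup stabilising $\C v_c$.
Conjugating $\gamma$ within its parabolic subgroup, we may assume that it lies in $H$.
Let $b$ be the remaining index in $\{1,2,3\}$.
Choose an extremal $H$-weight vector $v_b$, in $R_b^+$ or in $R_b^-$, on which $\gamma$ has non-negative weight.
Then $\gamma$ contracts $(v_a, v_b)$ to $(0,v_b)$ or to $0$, so $(v_a, v_b)$ is null.
By Lemma \ref{exchange}, $(v_b, v_c)$ is semistable.

The non-zero $H$-weights of $v_b$ and $v_c$ are therefore proportional.
So a subtorus $H' \subseteq H$ of codimension 1 fixes $(v_b, v_c)$.
By Lemma \ref{free}(b), $H'$ lies in the identity component $G'$ of the kernel of $G$ on $\bigoplus_{p \neq b,c} R_p^+$.
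As $H$ does not lie in $G'$, the torus $H'$ is maximal in $G'$.
Thus $v_b$ and $v_c$ are highest weight vectors of weight zero for $G'$, and are fixed by it.
Since $G'$ is normal and $R_b^\pm, R_c^\pm$ are irreducible, $G'$ acts trivially on all of $V$.
Hence $G' = 1$, and $G$ has rank 1.

If $G$ is not $\C^\times$, then $R_p^+ = \Sym^{i_p} \C^2$ with $i_p \geq 1$.
If $i_p \geq 2$, the binary form $x^{i_p} + y^{i_p}$ is semistable and is fixed by a non-central element of $\SL_2$.
Such an element acts non-trivially on every other summand, contradicting Lemma \ref{free}(b).
So every $i_p$ is 1.
\end{proof}

\subsection{Recovering the cone}
\label{recover}

We now fix the signs.
If $G = \C^\times$, choose them so that $R = R^\epsilon$ has at least three positive and at least three negative weights.
If $G = \SL_2$, take all signs positive, so that $R = \C^2 \otimes \C^k$.
Let $R^\circ$ be the semistable locus.
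In both cases
\begin{equation}
\label{codim}
\operatorname{codim} (R \setminus R^\circ) \geq \dim G + 2.
\end{equation}
Moreover $G$ acts freely on $R^\circ$.
This is clear for $\SL_2$.
For $\C^\times$, apply Lemma \ref{free}(b) to two non-zero coordinates with weights of opposite signs.
So $R^\circ$ is a principal $G$-bundle over $B^\circ = B^\epsilon \setminus \{o\}$.
Put $U = \pi^{-1}(B^\circ) \subseteq C$.

\begin{lemma}
\label{big}
The complement of $U$ has codimension at least 2.
\end{lemma}
\begin{proof}
Suppose that it has a component $D$ which is a divisor.
If $D$ missed $N$, it would have degree zero on one twistor line, and hence on all of them.
Every twistor line meeting $D$ would then lie in $D$.
Thus $D$ would be $\HH^\times$-stable, and so complex for $I_2$ as well as $I_1$.
This is impossible in real codimension 2.

So there is a point $y \in D \cap N$.
Identify $\nu_y$ with $V$ by parallel transport.
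By \eqref{codim}, some plane in $R$ contains no non-zero null vector.
Take a smooth surface germ at $y$ tangent to this plane.
The leading terms of the invariants show that it meets $\pi^{-1}(o)$ only at $y$.
But it must meet $D$ in a curve.
\end{proof}

Write $\pi_* \cO_U = \bigoplus_{i \geq 0} \cA_i$ for the grading by $\lambda_\epsilon$.
The next lemma is the commutative analogue of a result of Roytenberg on graded supermanifolds (\cite{Roytenberg}).
It applies to any smooth symplectic variety which is contracted onto its fixed locus by a $\C^\times$-action giving the form weight 2.

\begin{lemma}
\label{atiyah}
The Poisson bracket makes $\cA_1$ a symplectic vector bundle on $B^\circ$.
The graded Poisson variety $U$ is functorially determined by $B^\circ$ and this bundle.
\end{lemma}
\begin{proof}
By Bia{\l}ynicki-Birula's theorem (\cite{BB}) and Lemma \ref{interval},
$\bigoplus \cA_i$ is locally a polynomial algebra over $\cA_0 = \cO_{B^\circ}$, on generators of weights 1 and 2.
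The bracket has weight $-2$.
Its non-degeneracy along $B^\circ$ says that it is a symplectic form on $\cA_1$,
and that it identifies $\cA_2/\cA_1^2$ with the tangent sheaf of $B^\circ$.
It also identifies $\cA_1^2 = \Sym^2 \cA_1$ with $\mathfrak{sp}(\cA_1)$.
Hence $f \mapsto \{f, \cdot\}$ identifies $\cA_2$ with the Atiyah algebra of infinitesimal automorphisms of the pair $(B^\circ, \cA_1)$.
The whole algebra is generated by $\cA_1$ and $\cA_2$, subject only to this identification of $\Sym^2 \cA_1$,
and the brackets of the generators are the natural ones.
\end{proof}

\begin{lemma}
\label{associated}
The bundle $\cA_1$ is $T$-equivariantly isomorphic to $R^\circ \times_G A^*$,
for a symplectic $G$-module $A$ on which $T$ acts trivially.
\end{lemma}
\begin{proof}
Let $\cE$ be the pull-back of $\cA_1$ to $R^\circ$.
By Lemma \ref{free}(a), $T_p$ acts trivially on the fibres of $\cE$ over $\{v_p = 0\}$.

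If $G = \C^\times$, put $L = T$.
Over the open orbit of $L$ in $R = \C^k$, the bundle $\cE$ has an $L$-invariant frame.
By the previous paragraph, this extends as a frame across the general points of each coordinate hyperplane.
By Hartogs' theorem it extends to $R^\circ$.

If $G = \SL_2$, put $L = \GL_k$.
This group acts on $C$ by Proposition \ref{extension}, commuting with $\lambda_\epsilon$, and it is transitive on $R^\circ$.
The stabiliser of a point of $R^\circ \cap (R_1^+ \oplus R_2^+)$ is $\GL_{k-2} \ltimes \C^{2(k-2)}$.
This is generated by its conjugates of $T_k$, and so acts trivially on the fibre.
Again $\cE$ has an $L$-invariant frame.

In both cases let $A^*$ be the space of $L$-invariant sections.
It is $G$-stable because $G$ commutes with $L$,
and the symplectic form is constant on it because $L$ has a dense orbit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Let $M = R \oplus A \oplus R^*$, with moment map $\mu$,
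and let $Q \subseteq \mu^{-1}(0)$ be the part lying over $R^\circ$.
As $G$ acts freely on $R^\circ$, the equation $\mu = 0$ is affine-linear of full rank in the $R^*$ variable there.
So $U' = Q/G$ is a smooth symplectic variety, and a bundle of affine spaces over $B^\circ$.
Give $R$, $A$, $R^*$ the weights $0$, $1$, $2$.
By Lemmas \ref{atiyah} and \ref{associated}, there is a $T$-equivariant Poisson isomorphism $U \cong U'$
which matches this grading with that of $\lambda_\epsilon$.
It therefore matches the degree on $C$ with the usual degree on $M$.

By \eqref{codim}, $\mu^{-1}(0) \setminus Q$ has codimension at least $\dim G + 2$ in $M$.
So $\mu^{-1}(0)$ is a complete intersection in which the smooth open set $Q$ has complement of codimension at least 2.
In particular it is normal.
Together with Lemma \ref{big}, this gives
$$
\C[C] = \cO(U) \cong \cO(Q)^G = \C[\mu^{-1}(0)]^G.
$$

It remains to show that $M$ is admissible.
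Suppose that $0 \neq u \in \mu^{-1}(0)$ has closed orbit and stabiliser $G_u \neq 1$.
Then $G_u$ is reductive, so by Proposition \ref{rankone} it fixes no non-zero vector of $R_p^+ \oplus R_p^-$ for some $p$.
Hence $T_p$ fixes $u$.
The image of $u$ is a point of the symplectic manifold $C$, and $T_p$ acts non-trivially on the tangent space there.
So there are $G$-invariant polynomials $f, g$ on $M$, of non-zero weight under $T_p$, with $\{f,g\}(u) \neq 0$.
But $df(u)$ is a $G_u$-invariant linear form on $R_p^+ \oplus R_p^-$, and so is zero.
This contradiction and Lemma \ref{admissible} complete the proof.
\end{proof}

\section{The Classification}

In this section we show that a torus of dimension 17 always leads to a split torus of dimension 6.
By Lemma \ref{dichotomy}, the alternative is a chain of obstructed fixed loci,
and we rule this out by placing the chain inside a standard cone.

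\subsection{Fixed loci in standard cones}

\begin{lemma}
\label{chain}
Let tori $T^{(0)} \supseteq T^{(1)}$ act on a standard cone $C$.
Let $N_0 \subseteq N_1$ be components of their fixed loci, with $n(N_0) \geq 2$.
Then either $N_0$ is unobstructed in $N_1$, or $N_1$ is unobstructed in $C$.
\end{lemma}
\begin{proof}
First consider a torus acting on a toric cone $Y$, with a fixed component $N$.
Enlarge its image to a torus of dimension $n(Y)$.
This has isotropic orbits in $N$, so the subgroup fixing $N$ pointwise has dimension at least $n(Y) - n(N)$.
It acts faithfully on the normal space, so it is a maximal torus of the symplectic group, and contains $-1$.
Thus $N$ is unobstructed in $Y$.
The lemma therefore holds if $C$ or $N_1$ is toric.

This leaves the case $\overline{C} = M \red \SL_2$, with $M = A \oplus (\C^2 \otimes \C^m)$ as in the Main Theorem.
Here $\C[C]_2 = (\Sym^2 M^*)^{\SL_2} = \mathfrak{so}_m$, so after an isogeny $T^{(1)}$ acts through $\mathrm{SO}_m$.
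Let $u \in \mu^{-1}(0)$ lie over a point of $N_1$.
As the orbit of $u$ is free, its stabiliser in $T^{(1)} \times \SL_2$ is the graph of a homomorphism $\rho \colon T^{(1)} \to \SL_2$.

If $\rho$ is trivial, let $\sigma$ act by $+1$ on the $T^{(1)}$-fixed part of $M$ and by $-1$ on the other weight spaces.
It descends to an automorphism of $C$ which fixes $N_1$ and acts by $-1$ on its normal bundle.
So $N_1$ is unobstructed in $C$.

Otherwise $\rho$ has weights $\pm \chi$ on $\C^2$, with $\chi \neq 0$.
Let $l$ be the multiplicity of $\chi$ in $\C^m$.
Since $A$ has no zero weight, the subspace of $M$ fixed by the graph of $\rho$ is $T^*\C^l$,
and the fixed part of $\mathfrak{sl}_2$ is a Cartan subalgebra.
Hence $N_1$ is $T^*\C^l \red \C^\times$ without its origin, that is, the minimal nilpotent orbit of $\mathfrak{sl}_l$.
This is toric.
\end{proof}

\subsection{Proof of the Main Theorem}

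We use the following theorem of Bonnice-Edelstein (\cite{BE}),
a consequence of Hansen's generalisation of the Sylvester-Gallai theorem (\cite{Hansen}; see also \cite[Corollary 1.1]{GK}).
\emph{Among any finite set of lines through the origin which spans a real vector space of dimension at least $2k-1$,
there are $k$ independent lines whose span contains no other line of the set.}

Let $C$ be a simply-connected cone with a faithful action of a torus $T$ of dimension at least 17.
The identity component of the stabiliser of an eigenpoint $y$ has dimension at least 16, and acts faithfully on $T_yC$.
Let $T^{(0)}$ be the identity component of the kernel of one of its non-zero weights.
Then $\dim T^{(0)} \geq 15$.
The component $N_0$ of its fixed locus through $y$ has $n(N_0) \geq 2$,
since its tangent space contains both that weight space and the directions of the $\HH^\times$-orbit.

Suppose that $C$ is not standard.
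By Theorem \ref{split} and Lemma \ref{dichotomy}(a), $N_0$ is obstructed in $C$.
By Lemma \ref{dichotomy}(b), it is obstructed in a fixed component $N_1$ of a subtorus $T^{(1)}$ of dimension at least 13.
By the same argument, $N_1$ is obstructed in a fixed component $N_2$ of a subtorus $T^{(2)} \subseteq T^{(1)}$ of dimension at least 11.

Apply the theorem above, with $k = 6$, to the lines spanned by the weights of $T^{(2)}$ on the normal bundle of $N_2$.
Let $\beta_1, \ldots, \beta_6$ be longest weights on the six lines obtained,
and let $\Gamma \subseteq T^{(2)}$ be their common kernel, which may be disconnected.
The normal weights which are trivial on $\Gamma$ are those in the lattice generated by the $\beta_p$.
These are exactly $\pm\beta_1, \ldots, \pm\beta_6$.
So $T^{(2)}/\Gamma$ acts on the component $C' \supseteq N_2$ of the fixed locus of $\Gamma$,
and is split of dimension 6 along $N_2$.

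As $T^{(0)}$ fixes $y$, its action lifts to the universal cover of $C'$.
Replace $C'$ by this cover, and each $N_i$ by the component of its preimage through a fixed lift of $y$.
By Theorem \ref{split}, $C'$ is standard.
But $N_0$ is obstructed in $N_1$, and $N_1$ is obstructed in $N_2$ and hence in $C'$.
This contradicts Lemma \ref{chain}, so $C$ is standard.

For the converse, take $M \red G$ as in (2) or (3), with $n \geq 17$ or $m \geq 34$.
We can write $M = R \oplus A' \oplus R^*$ with $R$ as in section \ref{recover}.
As shown there, $M \red G$ is normal, and $U'$ is an open subset with complement of codimension at least 2.
By Lemma \ref{admissible}, $M \red G$ is smooth and symplectic away from the origin.
It is therefore an isolated symplectic singularity (\cite[(1.2)]{Beauville}).
It has a faithful action of a torus of dimension $n$ in case (2), and $\lfloor m/2 \rfloor$ in case (3).
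Finally, $U'$ is a bundle of affine spaces over $R^\circ/G$, and this is simply-connected by \eqref{codim}.
So the smooth locus is simply-connected too.
\qed

\subsection{Symmetry algebras and \texorpdfstring{$\Q$}{Q}-factorial terminalisations}

We now deduce the Corollary.
A simple Lie algebra of rank $r \leq 16$ has Coxeter number at most 32, and so has dimension at most $33r$.
Hence a reductive Lie algebra of rank at most 16 has dimension at most 528, which gives (a).

For (b), the open set $U'$ shows that the class group of $M \red G$ is
$\operatorname{Pic}(R^\circ/G) = \operatorname{Hom}(G, \C^\times)$.
This is trivial in case (3), and is $\Z$ in case (2).
An isolated symplectic singularity of dimension at least 4 is terminal, so its $\Q$-factorial terminalisations are small.
Each is therefore determined by the ray of a relatively ample divisor class.
In case (2) there are two rays, and both are realised by the GIT quotients of $\mu^{-1}(0)$ at non-zero characters.
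\qed

\begin{remark}
The rank does not decrease on passing to the universal cover.
So every isolated symplectic singularity of rank at least 17 is a finite quotient of one of the varieties (1)--(3).
Behaviour such as the 12 terminalisations found in \cite{Berry} is confined,
for locally simply-connected singularities, to rank at most 16.
\end{remark}

\appendix

\section{The vanishing theorem}

We prove Lemma \ref{vanishing}, by combining the Penrose transform with the maximum principle on the cone.

Write $TN \otimes \C = E \otimes \C^2$, so that each $v \in E$ gives two complex tangent vectors $v_0, v_1$.
Under the action map $N \times \HH^\times \to N$, the $(0,1)$-vectors along $N \times \{q\}$ are the $v_q = q_0v_0 + q_1v_1$,
where $q_0, q_1$ are suitable holomorphic linear coordinates on $\HH$.
The instanton condition says that the curvature of $\cE$ on $(v_A, w_B)$ is skew in $A, B$ and symmetric in $v, w$.

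Represent a class in $H^1(Z_N, \cE(-l))$ by a $\bar\partial$-closed form $\theta$.
Pull it back to $N \times \PP^1$, and multiply by a homogeneous polynomial $p(q_0,q_1)$ of degree $l-2$.
Let $a$ be the component along $\PP^1$, which has values in $\cE \otimes \cO(-2)$.
Let $b_v$ be the value on $v_q$, which has values in $\cE \otimes \cO(-1)$.
With $\bar\partial$ now taken along $\PP^1$, closedness gives
$$
\nabla_{v_q} a = \bar\partial b_v, \qquad \nabla_{v_q} b_w = \nabla_{w_q} b_v.
$$
Put $c_A = \nabla_{w_A} b_v - \nabla_{v_A} b_w$.
The second equation says that $q_0c_0 + q_1c_1 = 0$, so $c_1 = q_0 c$ for a smooth section $c$ of $\cE \otimes \cO(-2)$.
Since the curvature vanishes on $(v_1, w_1)$, the first equation gives
$$
(\nabla^2_{w_1, v_0} - \nabla^2_{v_1, w_0}) \, a = \bar\partial c.
$$
Hence this operator annihilates the section $\psi = \int_{\PP^1} a$ of $\cE$.
Take $w$ to be the quaternionic conjugate of $v$.
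The curvature terms cancel on symmetrising,
and we find that $\nabla^2 \psi$ has trace zero on every quaternionic line in $TN$.
So the Hessian of $|\psi|^2$ has non-negative trace on every such line.

The function $|\psi|^2$ is homogeneous of degree $-2l$.
Let $h$ be its maximum on the unit link, attained at $y$.
As $n(N) \geq 2$, some quaternionic line at $y$ is orthogonal to $e$.
Along a unit-speed geodesic tangent to this line, the squared radius is $1 + t^2$, so $|\psi|^2 \leq h(1+t^2)^{-l}$.
The trace of the Hessian on this line is therefore at most $-8lh$, and so $h = 0$.

Thus $\psi = 0$ for every $p$.
By Serre duality $\theta$ is exact on every twistor line.
The primitives are unique, so they form a smooth section of $\cE(-l)$.
Subtracting its $\bar\partial$, we may assume that $\theta$ vanishes along the twistor lines.
Then $\theta(v_q)$ is holomorphic in $q$, and of degree $1 - l < 0$.
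Hence $\theta = 0$.
\qed

\section{Intersections of subcones}

We prove Lemma \ref{frankel}.
Put $n = n(C)$ and $I_0 = \mathrm{id}$.
If the links of $N_1$ and $N_2$ are disjoint, take a shortest geodesic $\gamma$ between them in $S$.
It is perpendicular to both.
Along $\gamma$, the vectors $e$ and $\gamma'$ span a plane which is parallel in $C$.
The orthogonal complement of its quaternionic span is a parallel bundle of quaternionic rank $n-2$.
At the two ends, this bundle meets $TN_1$ and $TN_2$ in ranks $n(N_1) - 1$ and $n(N_2) - 1$.
These ranks sum to more than $n-2$.
So there is a parallel unit field $v$ such that $I_0v, \ldots, I_3v$ are all tangent to the two links at the ends.

Let $\mathrm{Rm}$ be the curvature tensor of $C$.
By the K\"ahler identities, the sectional curvatures of $C$ on the four planes spanned by $\gamma'$ and $I_av$ sum to
$$
\mathrm{Rm}(\gamma', I_1\gamma', I_1v, v) + \mathrm{Rm}(\gamma', I_1\gamma', I_1I_2v, I_2v).
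$$
This is zero, because the curvature commutes with $I_2$.
By the Gauss equation, the corresponding sum for $S$ is 4.
The two links are totally geodesic, so the four second variations of length sum to $-4$ times the length of $\gamma$.
This contradicts minimality.
\qed

\end{document}
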